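\documentclass{amsart}
\usepackage{amsfonts}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}
\title[Conjugate points and scalar curvature]{Conjugate points on three-manifolds with a scalar curvature lower bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A complete three-dimensional manifold with nonnegative scalar curvature and without conjugate points is shown to be flat. In fact, it suffices that the geodesics through a single point be free of conjugate points. Nothing is assumed about the topology or the geometry at infinity. The proof estimates the constant term in the expansion of a Green's function at its pole, from below along the level sets and from above along geodesics. A second result concerns three-manifolds without conjugate points whose scalar curvature is at least $-6K$. At every point, the average mean curvature of the horospheres is at most $2\sqrt K$, and equality at one point forces constant curvature.
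\end{abstract}

\maketitle

\section{Introduction}

A classical theorem of Hopf \cite{H}, extended to all dimensions by Green \cite{Gr}, says that a closed manifold without conjugate points has nonpositive total scalar curvature, and that the total vanishes only if the metric is flat. The proof integrates the Riccati equation over the unit tangent bundle, so it does not carry over to noncompact manifolds. There, the absence of conjugate points is known to imply flatness under various further hypotheses. Nonnegative Ricci curvature is enough, by the splitting theorem \cite{CG}. Nonnegative scalar curvature is enough if the positive or the negative part of the Ricci curvature is integrable, by Guimar\~aes \cite{Gu}. Croke \cite{C2} treated metrics that are Euclidean outside a compact set, and Guillarmou, Mazzucchelli and Tzou \cite{GMT} treated metrics that approach the Euclidean one sufficiently fast. To our knowledge, it has remained open in every dimension $n\geq 3$ whether nonnegative scalar curvature alone is enough. In this note we settle the question for $n=3$.

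All manifolds are connected and have no boundary, and $S$ denotes the scalar curvature. We call a geodesic $\gamma:\mathbb R\to M$ \emph{free of conjugate points} if no two of its points are conjugate along it.

\begin{theorem}\label{A}
Let $(M,g)$ be a complete three-dimensional manifold with $S\geq 0$. If there is a point $p$ such that every geodesic through $p$ is free of conjugate points, then $M$ is flat.
\end{theorem}

\begin{corollary}\label{B}
A complete three-dimensional manifold with nonnegative scalar curvature and without conjugate points is flat.
\end{corollary}

Theorem \ref{A} may be read as a splitting theorem for scalar curvature. A single line gives no rigidity in this setting, as one sees from the Schwarzschild manifold, but lines in all directions through one point do. It is essential that the geodesics be followed both ways, since the vertex of a paraboloid in $\mathbb R^4$ has no conjugate points.

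We deduce Theorem \ref{A} from a comparison theorem for the volume element. Recall that $p$ is a \emph{pole} if $\exp_p$ is a diffeomorphism. Let $\Sigma_p$ be the unit sphere of $T_pM$, and write the volume element in polar coordinates as $J(r,v)\,dr\,dv$, where $v\in\Sigma_p$. Since $J=r^2+O(r^4)$ as $r\to0$, we may define
\begin{equation*}
\mu(v)=\int_0^\infty\left(\frac1{J(r,v)}-\frac1{r^2}\right)dr,
\qquad
\bar\mu=\frac1{4\pi}\int_{\Sigma_p}\mu(v)\,dv .
\end{equation*}
Both take values in $(-\infty,\infty]$. On the simply connected space form of curvature $-K\leq 0$ one has $\mu=-\sqrt K$.

\begin{theorem}\label{C}
Let $(M,g)$ be a complete three-dimensional manifold with $S\geq0$ and with a pole $p$. Then $\bar\mu\geq 0$, and equality holds if and only if $M$ is isometric to $\mathbb R^3$.
\end{theorem}

If the Ricci curvature is nonnegative, this follows from Bishop's inequality $J\leq r^2$. No such pointwise bound holds under a scalar curvature assumption.

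The second part of the paper allows negative scalar curvature. On a manifold without conjugate points, let $H_\infty(v)$ be the mean curvature of the horosphere determined by the unit vector $v\in\Sigma_p$. This is the limit as $L\to\infty$ of the mean curvature at $p$ of the sphere of radius $L$ about $\exp_p(Lv)$, computed in the universal cover. In hyperbolic three-space $H_\infty=2$.

\begin{theorem}\label{D}
Let $(M,g)$ be a complete three-dimensional manifold without conjugate points, with $S\geq-6K$ for a constant $K\geq0$. Then at every point $p$,
\begin{equation*}
\frac1{4\pi}\int_{\Sigma_p}H_\infty(v)\,dv\leq 2\sqrt K .
\end{equation*}
Equality holds at some point if and only if $M$ has constant curvature $-K$.
\end{theorem}

For closed $M$, the bound on the average of $H_\infty$ over the whole unit tangent bundle is the entropy estimate of Freire and Ma\~n\'e \cite{FM}. Theorem \ref{D} gives the bound on each fiber separately, and it does not require compactness.

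Our starting point is the method of Munteanu and Wang \cite{MW}. They integrate the Bochner formula for the Green's function $G$ over its level sets, rewrite the Ricci term by the Gauss equation as in Schoen and Yau \cite{SY} and Stern \cite{St}, and apply the Gauss-Bonnet theorem. We use this method to estimate the constant $a$ in the expansion
\begin{equation*}
G=\frac1{4\pi r}+a+o(1)\qquad\text{as }r\to0 .
\end{equation*}
Nonnegative scalar curvature gives $a\geq0$. The new observation is that geodesics bound the same constant from the other side. Sending the flux of $G$ along the geodesics from $p$ gives $4\pi a\leq\bar\mu$, by Thomson's principle (see \cite{LS}). In dimension three, $1/J$ has the same homogeneity as the integrand in the classical formula for stable Jacobi fields, and the index form then yields $\mu(v)+\mu(-v)\leq0$ along a geodesic free of conjugate points. Both halves of the argument are special to dimension three, and we do not know whether Corollary \ref{B} holds in higher dimensions.

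The sign of $a$ is a form of the positive mass theorem. When $G$ tends to zero at infinity it follows from the gradient estimate of Colding and Minicozzi \cite{CM}. In general it can be obtained by applying the positive mass theorem with arbitrary ends \cite{LUY,LLU} to the metrics $(G+\delta)^4g$. We give a direct level set proof of the version we need. The vector field we use is a localized form of the one of Agostiniani, Mazzieri and Oronzio \cite{AMO}. Completeness enters through a barrier term of the kind used for Gromov's $\mu$-bubbles \cite{Gro} and for spacetime harmonic functions \cite{HKK,HKKZ}. For Theorem \ref{D} we replace the level sets of $G$ by those of the inverse mean curvature flow \cite{HI}, following the capacity estimate of Bray and Miao \cite{BM}.

Section \ref{s2} contains four lemmas. Theorems \ref{C} and \ref{A} are proved in Section \ref{s3}, and Theorem \ref{D} in Section \ref{s4}.

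\section{Preliminaries}\label{s2}

Throughout, $(M,g)$ is complete and three-dimensional. We begin with the estimate along a single geodesic. Its ingredients are standard, see \cite{Gr}.

\begin{lemma}\label{Jacobi}
Suppose that the geodesic $\gamma$ with $\gamma'(0)=v$ is free of conjugate points. Then $H_\infty(v)$ and $H_\infty(-v)$ are finite, and
\begin{equation*}
2\mu(v)\leq -H_\infty(v),\qquad H_\infty(v)+H_\infty(-v)\geq0 .
\end{equation*}
In particular, $\mu(v)+\mu(-v)\leq0$.
\end{lemma}

\begin{proof}
Identify the normal spaces of $\gamma$ with $v^\perp$ by parallel transport. Let $Y$ be the matrix solution of the Jacobi equation with $Y(0)=0$ and $Y'(0)=I$. Then $J=\det Y$, the matrix $Y^*Y'$ is symmetric, and $(Y^*Y)^{-1}=t^{-2}I+O(1)$ as $t\to0$. For $L>0$ put
\begin{equation*}
U_L(v)=\lim_{t\to0^+}\left(\int_t^L(Y^*Y)^{-1}ds-\frac1tI\right),
\qquad
Z(t)=Y(t)\int_t^L(Y^*Y)^{-1}ds .
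\end{equation*}
Differentiating twice and using the symmetry of $Y^*Y'$, we see that $Z$ solves the Jacobi equation. Also $Z(L)=0$ and $Z(t)=I+tU_L(v)+O(t^2)$. Thus $-\tr U_L(v)$ is the mean curvature at $\gamma(0)$ of the sphere of radius $L$ about $\gamma(L)$.

Given $e\in v^\perp$ and $L,L'>0$, consider the broken Jacobi field along $\gamma|_{[-L',L]}$ that equals $e$ at $t=0$ and vanishes at both ends. Its index form is nonnegative and equals $-\langle (U_L(v)+U_{L'}(-v))e,e\rangle$. Therefore
\begin{equation*}
U_L(v)+U_{L'}(-v)\leq0 .
\end{equation*}
Since $U_L(v)$ increases with $L$, the limit $H_\infty(v)=-\lim_{L\to\infty}\tr U_L(v)$ is finite, and $H_\infty(v)+H_\infty(-v)\geq0$.

Finally, $(Y^*Y)^{-1}$ is a positive $2\times2$ matrix with determinant $J^{-2}$, so
\begin{equation*}
\frac2J\leq\tr (Y^*Y)^{-1}.
\end{equation*}
Integrate over $[t,L]$, subtract $2/t$, and let $t\to0$ and then $L\to\infty$. This gives $2\mu(v)\leq-H_\infty(v)$.
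\end{proof}

The next lemma reduces the comparison theorems to the construction of test functions. Let $p$ be a pole and write $B_\rho=B(p,\rho)$. For a compactly supported Lipschitz function $f$ on $M\setminus B_\rho$, set
\begin{equation*}
Q_\rho(f)=\frac1{2\pi}\int_{\Sigma_p}f(\rho,v)\,dv-\int_{M\setminus B_\rho}|\nabla f|^2-\frac1{4\pi\rho}.
\end{equation*}

\begin{lemma}\label{test}
Let $p$ be a pole and $S\geq-6K$ with $K\geq0$. Suppose that there are $\rho_i\to0$ and functions $f_i$ with
\begin{equation*}
\liminf_{i\to\infty}Q_{\rho_i}(f_i)\geq-\frac{\sqrt K}{4\pi}.
\end{equation*}
Then $\bar\mu\geq-\sqrt K$. If equality holds, then $M$ has constant curvature $-K$.
\end{lemma}

\begin{proof}
We may assume $\bar\mu<\infty$. Let $X=(4\pi J)^{-1}\partial_r$. In polar coordinates,
\begin{align*}
\int_{M\setminus B_\rho}\langle\nabla f,X\rangle&=-\frac1{4\pi}\int_{\Sigma_p}f(\rho,v)\,dv,\\
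\int_{M\setminus B_\rho}|X|^2&=\frac1{16\pi^2}\int_{\Sigma_p}\int_\rho^\infty\frac{dr\,dv}{J}
=\frac1{4\pi}\left(\frac1\rho+\bar\mu\right)+O(\rho).
\end{align*}
Hence
\begin{equation}\label{thomson}
\int_{M\setminus B_{\rho_i}}|\nabla f_i+X|^2=\frac{\bar\mu}{4\pi}-Q_{\rho_i}(f_i)+O(\rho_i),
\end{equation}
and the inequality follows.

Assume now that $\bar\mu=-\sqrt K$. By \eqref{thomson}, $\nabla f_i\to-X$ in $L^2_{\mathrm{loc}}(M\setminus\{p\})$. So the one-form $J^{-1}dr$ is closed, which means that $J=y(r)^2$ depends only on $r$. The sphere $\partial B_r$ then has area $4\pi y^2$ and constant mean curvature $H=2y'/y$. Let $\kappa$ be its Gauss curvature and $A^\circ$ its trace-free second fundamental form. The Riccati and Gauss equations give
\begin{equation*}
2H'+\frac32H^2=2\kappa-S-|A^\circ|^2 .
\end{equation*}
Integrating over $\partial B_r$ and using the Gauss-Bonnet theorem, we get
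\begin{equation*}
e(r):=1+3Ky^2-(y')^2-2yy''=\frac1{8\pi}\int_{\partial B_r}\left(S+6K+|A^\circ|^2\right)\geq0 .
\end{equation*}
The function $m=y\,(1+Ky^2-(y')^2)$ satisfies $m(0)=0$ and $m'=y'e$.

We claim that $y'\leq\sqrt{1+Ky^2}$. If not, take a maximal interval on which $y'>\sqrt{1+Ky^2}$. On it $m$ is negative and nondecreasing, while $m$ vanishes at the left endpoint. This is impossible.

It follows that $y\leq s_K$, where $s_K(r)=\sinh(\sqrt Kr)/\sqrt K$ and $s_0(r)=r$. Since
\begin{equation*}
\int_0^\infty\left(\frac1{y^2}-\frac1{r^2}\right)dr=-\sqrt K=\int_0^\infty\left(\frac1{s_K^2}-\frac1{r^2}\right)dr,
\end{equation*}
we must have $y=s_K$. Then $e=0$, so $A^\circ=0$, and each sphere $\partial B_r$ has both principal curvatures equal to $s_K'/s_K$. Integrating from $r=0$ shows that $g=dr^2+s_K^2\,g_{\mathbb S^2}$.
\end{proof}

We turn to the level sets. For a smooth function $u$, at points where $\nabla u\neq0$, write
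\begin{equation*}
w=|\nabla u|,\qquad \nu=\frac{\nabla u}{w},\qquad H=-\Div\nu=\frac{\langle\nabla w,\nu\rangle-\Delta u}{w}.
\end{equation*}
Thus $H$ is the mean curvature of the level set with respect to $-\nu$. Its Gauss curvature is denoted by $\kappa$. The following is the computation of \cite{St,MW}, in the form of \cite{HKK} that does not require $u$ to be harmonic.

\begin{lemma}\label{Bochner}
Wherever $w>0$,
\begin{align}
\Div\left(\nabla w-(\Delta u)\nu\right)&\geq \Ric(\nu,\nu)\,w+H\Delta u,\label{B1}\\
\Div\left(\nabla w-(\Delta u)\nu\right)&\geq \left(\frac34H^2+\frac S2-\kappa\right)w+H\Delta u.\label{B2}
\end{align}
\end{lemma}

\begin{proof}
Let $A$ be the second fundamental form of the level set, and $\nabla^T$ the tangential gradient. Then
\begin{equation*}
|\nabla^2u|^2-|\nabla w|^2=|\nabla^Tw|^2+w^2|A|^2 .
\end{equation*}
The Bochner formula therefore reads
\begin{equation*}
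\Delta w=\frac{|\nabla^Tw|^2}{w}+\left(|A|^2+\Ric(\nu,\nu)\right)w+\langle\nabla\Delta u,\nu\rangle .
\end{equation*}
Subtracting $\Div((\Delta u)\nu)=\langle\nabla\Delta u,\nu\rangle-H\Delta u$ gives \eqref{B1}. For \eqref{B2}, keep the term $|A|^2$, and use the Gauss equation $2\Ric(\nu,\nu)=S-2\kappa+H^2-|A|^2$ together with $|A|^2\geq H^2/2$.
\end{proof}

The last lemma provides the function to which Lemma \ref{Bochner} will be applied. It is a Dirichlet Green's function with an absorption term.

\begin{lemma}\label{Green}
Let $p$ be a pole, $B=B_L$, and let $G_B$ be the Dirichlet Green's function of $B$ with pole $p$. Let $\varepsilon>0$, and let $h\geq0$ be a smooth function on $\overline B$ that vanishes near $p$. Then there is $G\in C^\infty(\overline B\setminus\{p\})$ with
\begin{equation}\label{eqG}
\Delta G=-\delta_p+\frac{h\,|\nabla G|^2}{\sqrt{|\nabla G|^2+\varepsilon^2}}\ \text{ in }B,\qquad G=0\ \text{ on }\partial B,
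\end{equation}
which has the following properties.
\begin{enumerate}
\item[(i)] $0<G\leq G_B$ in $B\setminus\{p\}$, and $\nabla G\neq0$ on $\partial B$.
\item[(ii)] There is a constant $a$ such that, as $r\to0$,
\begin{equation*}
\left|\nabla^k\left(G-\frac1{4\pi r}-a\right)\right|=O(r^{\frac12-k}),\qquad k=0,1,2 .
\end{equation*}
\item[(iii)] For each regular value $t>0$, the level set $l(t)=\{G=t\}$ is a closed connected surface and $\int_{l(t)}|\nabla G|\leq1$. Equality holds for all large $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
Writing $G=G_B+z$ turns \eqref{eqG} into $\Delta z=F(x,\nabla z)$ with $z=0$ on $\partial B$. Because $h$ vanishes near $p$, the function $F(x,\xi)\geq0$ is smooth, and it is uniformly Lipschitz in $\xi$. For $\tau\in[0,1]$, any solution of $\Delta z=\tau F(x,\nabla z)$ with zero boundary values solves a linear equation
\begin{equation*}
\Delta z-\langle b,\nabla z\rangle=\tau F(x,0),
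\end{equation*}
where $b$ is bounded independently of $z$ and $\tau$. The maximum principle and the $W^{2,q}$ estimates bound $z$ in $C^{1,\alpha}(\overline B)$. The Leray-Schauder theorem then gives a solution for $\tau=1$, and it is smooth by Schauder theory. See \cite[Theorems 3.7, 9.13, 11.3 and 6.19]{GT}.

Since $z$ is subharmonic, $G\leq G_B$. Away from $p$, equation \eqref{eqG} has the form $\Delta G=\langle b,\nabla G\rangle$ with $b$ bounded. So $G$ obeys the strong maximum and minimum principles and the Hopf lemma. This proves (i).

Near $p$ we have $\Delta r=2/r+O(r)$. Hence $\psi=\Delta(G-\frac1{4\pi r})$ has no point mass at $p$, and satisfies $\psi=O(r^{-1})$ and $\nabla\psi=O(r^{-2})$. In particular $\psi\in L^2$, so $G-\frac1{4\pi r}$ lies in $W^{2,2}\subset C^{1/2}$ near $p$. Let $a$ be its value at $p$. This gives (ii) for $k=0$. The other two cases follow from the interior Schauder estimates on dyadic annuli.

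For (iii), the maximum principle shows that every component of $\{G>t\}$ contains a punctured neighborhood of $p$. The minimum principle shows that every component of $\{G<t\}\subset\overline B$ contains $\partial B$. So both sets are connected. If $l(t)$ had two components, we could join them by a path on each side and obtain a loop crossing one of them exactly once. This cannot happen in a ball. Lastly,
\begin{equation*}
\int_{l(t)}|\nabla G|=1-\int_{\{G>t\}}\frac{h\,|\nabla G|^2}{\sqrt{|\nabla G|^2+\varepsilon^2}},
\end{equation*}
and $h$ vanishes on $\{G>t\}$ when $t$ is large.
\end{proof}

\section{Nonnegative scalar curvature}\label{s3}

The main work of this section is the proof of Theorem \ref{C}, whose statement we repeat.

\begin{theorem}\label{main}
Let $(M,g)$ be a complete three-dimensional manifold with $S\geq0$ and with a pole $p$. Then $\bar\mu\geq 0$, and equality holds if and only if $M$ is isometric to $\mathbb R^3$.
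\end{theorem}

\begin{proof}
On $\mathbb R^3$ we have $\bar\mu=0$. By Lemma \ref{test}, it is therefore enough to find, for each $\delta>0$, a radius $\rho<\delta$ and a function $f$ with
\begin{equation}\label{goal}
Q_\rho(f)\geq-2\delta .
\end{equation}
If $M$ is parabolic, then $B_\rho$ has zero capacity. We may take $f=1/\rho$ on $\partial B_\rho$ with $\int|\nabla f|^2\leq1$, and \eqref{goal} holds for small $\rho$.

Assume from now on that $M$ is nonparabolic. The Dirichlet Green's functions $G_B$ lie below the minimal positive Green's function. By the maximum principle, there is a constant $T_1$, independent of $L>1$, such that $G_B\leq T_1$ on $B\setminus B_1$ for $B=B_L$.

We first choose the data in Lemma \ref{Green}. Take $R\geq1$ with
\begin{equation}\label{c1}
\frac6R\ln\left(1+\frac{T_1}\delta\right)\leq\delta .
\end{equation}
Let $\phi=\phi(r)$ be smooth, with $0\leq\phi\leq1$ and $|\phi'|\leq2/R$, equal to $1$ for $r\leq R$ and to $0$ for $r\geq2R$. Let $\chi=\chi(r)$ be smooth, with $0\leq\chi'\leq2$, equal to $0$ for $r\leq2R$ and to $1$ for $r\geq2R+1$. For $L_*>2R+2$ define
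\begin{equation*}
h=\frac{2\chi(r)}{L_*-r}\qquad\text{on }B_{L_*} .
\end{equation*}
With $N=\{2R\leq r\leq2R+1\}$ and $\eta=6/(L_*-2R-1)$, we have
\begin{equation}\label{hprime}
|\nabla h|\leq\frac12h^2+\eta\,1_N .
\end{equation}
Fix $L_*$ so large that
\begin{equation}\label{c2}
\eta\sqrt{T_1\operatorname{Vol}(N)}\leq\delta .
\end{equation}
The mean curvature of $\partial B_L$ stays bounded as $L\to L_*$, while $h$ tends to infinity. So we can fix $L\in(2R+1,L_*)$ such that
\begin{equation}\label{c3}
h+H_{\partial B_L}\geq0\quad\text{on }\partial B_L .
\end{equation}
Set $B=B_L$ and choose $\varepsilon>0$ with
\begin{equation}\label{c4}
\varepsilon\int_Bh^2\leq\delta .
\end{equation}
Let $G$ be given by Lemma \ref{Green}. We use the notation $w,\nu,H,\kappa$ of Lemma \ref{Bochner} with $u=G$. Our aim is to show that the constant in Lemma \ref{Green}(ii) satisfies
\begin{equation}\label{aim}
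a\geq-\delta .
\end{equation}

On the set $\{w>0\}$ consider the vector field
\begin{equation*}
V=\nabla w-(\Delta G)\nu+\left(h-\frac{3\phi w}{G+\delta}\right)\nabla G .
\end{equation*}
Its normal component is
\begin{equation}\label{normal}
\langle V,\nu\rangle=\left(H+h-\frac{3\phi w}{G+\delta}\right)w .
\end{equation}
We claim that
\begin{equation}\label{divV}
\Div V\geq-\kappa w-E,\qquad\text{where }E=\frac{3|\nabla\phi|\,w^2}{G+\delta}+\eta\,1_Nw+\varepsilon h^2 .
\end{equation}

Suppose first that $r\leq2R$. There $h$ and $\nabla h$ vanish, $\Delta G=0$, and $\langle\nabla w,\nabla G\rangle=Hw^2$. Put $q=w/(G+\delta)$. By \eqref{B2} and $S\geq0$,
\begin{align*}
\Div V&\geq\left(\frac34H^2-3\phi Hq+3\phi q^2-\kappa\right)w-\frac{3|\nabla\phi|\,w^2}{G+\delta}\\
&=\left(\frac34(H-2\phi q)^2+3\phi(1-\phi)q^2-\kappa\right)w-\frac{3|\nabla\phi|\,w^2}{G+\delta},
\end{align*}
which gives \eqref{divV}.

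Suppose next that $r>2R$. There $\phi=0$ and $\Delta G=\theta hw$, where $\theta=w/\sqrt{w^2+\varepsilon^2}\leq1$. By \eqref{B2},
\begin{align*}
\Div V&\geq\left(\frac34H^2+\theta hH+\theta h^2-|\nabla h|-\kappa\right)w\\
&\geq\left(\theta h^2-\frac13\theta^2h^2-|\nabla h|-\kappa\right)w
\geq\left(\frac12\theta h^2-|\nabla h|-\kappa\right)w .
\end{align*}
Since $\theta w\geq w-\varepsilon$, the bound \eqref{hprime} yields \eqref{divV} in this case too.

The error $E$ has small integral. Indeed, $G\leq T_1$ on $B\setminus B_1$, and by the co-area formula and Lemma \ref{Green}(iii),
\begin{equation*}
\int_{\{G\leq T_1\}}w^2\leq T_1,\qquad
\int_{\{G\leq T_1\}}\frac{w^2}{G+\delta}\leq\ln\left(1+\frac{T_1}\delta\right).
\end{equation*}
Using \eqref{c1}, \eqref{c2} with the Cauchy-Schwarz inequality, and \eqref{c4}, we obtain
\begin{equation}\label{err}
\int_BE\leq3\delta .
\end{equation}

We now integrate \eqref{divV}, treating the critical points of $G$ as in \cite{AMO}. Take $T$ so large that $\{G\geq T\}\subset B_1$ and $w>0$ on this set. Let $D=\{0\leq G\leq T\}$. It is compact, and $w>0$ on its boundary. In this paragraph $C$ may depend on $G$ and $T$. On $D\cap\{w>0\}$ we have
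\begin{equation*}
|\Delta G|\leq Cw,\qquad |H|\,w\leq C,\qquad |\nabla w|\leq C .
\end{equation*}
It follows that $|V-\nabla w|\leq Cw$ and, by \eqref{B1}, that $\Div V\geq-C$. Let $\zeta$ be a smooth nondecreasing function that is $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$, and put $\zeta_s=\zeta(w/s)$. Since $\langle\nabla w,V\rangle\geq-\frac14|V-\nabla w|^2\geq-Cw^2$, we have $\langle\nabla\zeta_s,V\rangle\geq-Cs$. For small $s$, the divergence theorem applied to $\zeta_sV$ gives
\begin{equation*}
\int_D\zeta_s\Div V\leq\int_{l(T)}\langle V,\nu\rangle-\int_{\partial B}\langle V,\nu\rangle+Cs .
\end{equation*}
On $\partial B$ the function $H$ equals $H_{\partial B_L}$, so the integral over $\partial B$ is nonnegative by \eqref{normal} and \eqref{c3}. Letting $s\to0$ and using Fatou's lemma, we find that $\Div V$ is integrable on $D\cap\{w>0\}$ and
\begin{equation}\label{upper}
\int_{D\cap\{w>0\}}\Div V\leq\int_{l(T)}\langle V,\nu\rangle .
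\end{equation}

Almost every $t$ is a regular value of $G$. For such $t$ the surface $l(t)$ is closed and connected, so $\int_{l(t)}\kappa\leq4\pi$ by the Gauss-Bonnet theorem. The co-area formula and \eqref{divV} now give
\begin{equation*}
\int_{D\cap\{w>0\}}(\Div V+E)=\int_0^T\int_{l(t)}\frac{\Div V+E}{w}\,dt\geq-4\pi T .
\end{equation*}
Combine this with \eqref{normal}, \eqref{err} and \eqref{upper}. As $G=T$ on $l(T)$ and $\int_{l(T)}w=1$, the result can be written as
\begin{equation}\label{flux}
\int_{l(T)}\left(H-\frac{3w}{G+\delta}+4\pi G\right)w\geq-3\delta .
\end{equation}

By Lemma \ref{Green}(ii), as $r\to0$,
\begin{equation*}
w=\frac{1+O(r^{3/2})}{4\pi r^2},\qquad \nabla^2G(\nu,\nu)=\frac{1+O(r^{3/2})}{2\pi r^3}.
\end{equation*}
Since $H=\nabla^2G(\nu,\nu)/w$ near $p$, we have, up to errors of order $r^{1/2}$,
\begin{equation*}
H=\frac2r,\qquad \frac w{G+\delta}=\frac1r-4\pi(a+\delta),\qquad 4\pi G=\frac1r+4\pi a .
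\end{equation*}
Letting $T\to\infty$ in \eqref{flux}, we obtain $16\pi a+12\pi\delta\geq-3\delta$. This implies \eqref{aim}.

To finish, extend $G$ by zero outside $B$ and take $f=G$ on $M\setminus B_\rho$. For small $\rho$, the function $-\partial_rG$ is positive on $\partial B_\rho$ and has integral $1$. Since $G\Delta G\geq0$ away from $p$,
\begin{equation*}
\int_{B\setminus B_\rho}|\nabla G|^2\leq-\int_{\partial B_\rho}G\,\partial_rG=\frac1{4\pi\rho}+a+O(\rho^{1/2}).
\end{equation*}
Also,
\begin{equation*}
\frac1{2\pi}\int_{\Sigma_p}G(\rho,v)\,dv=\frac1{2\pi\rho}+2a+O(\rho^{1/2}).
\end{equation*}
Thus $Q_\rho(f)\geq a+O(\rho^{1/2})$. By \eqref{aim}, inequality \eqref{goal} holds for all small $\rho$.
\end{proof}

Theorem \ref{A}, and with it Corollary \ref{B}, now follows.

\begin{corollary}
Let $(M,g)$ be a complete three-dimensional manifold with $S\geq 0$. If there is a point $p$ such that every geodesic through $p$ is free of conjugate points, then $M$ is flat.
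\end{corollary}

\begin{proof}
The hypotheses pass to the universal cover, so we may assume that $M$ is simply connected. The map $\exp_p$ has no critical points. It is therefore a covering map, and $p$ is a pole. Lemma \ref{Jacobi} gives $\mu(v)+\mu(-v)\leq0$ for every $v\in\Sigma_p$, so $\bar\mu\leq0$. By Theorem \ref{main}, $\bar\mu=0$ and $M$ is isometric to $\mathbb R^3$.
\end{proof}

\section{A negative lower bound for the scalar curvature}\label{s4}

When $K>0$, integrating \eqref{B2} over a level set produces the area of that level set, for which the Green's function gives no upper bound. We therefore use level sets whose area is known. The three results we need are as follows.

First, on a complete simply connected three-manifold without conjugate points every geodesic minimizes. By Croke's isoperimetric inequality \cite[Theorem 11]{C1}, there is then a constant $c>0$ such that
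\begin{equation}\label{iso}
\operatorname{Area}(\partial\Omega)\geq c\operatorname{Vol}(\Omega)^{2/3}
\end{equation}
for all bounded smooth domains $\Omega$.

Second, by a theorem of Xu \cite{X}, on a complete noncompact manifold satisfying \eqref{iso} the weak inverse mean curvature flow starting from any bounded smooth domain $\Omega$ has a proper solution. This is a locally Lipschitz function $u\geq0$ on $M\setminus\Omega$ that vanishes on $\partial\Omega$ and tends to infinity at infinity.

Third, we use the following facts from Huisken and Ilmanen \cite[Lemmas 1.6, 4.2, 5.1 and Formula 5.7]{HI}. Suppose that $M$ is diffeomorphic to $\mathbb R^3$ and that $\partial\Omega$ is connected. Put $N_0=\partial\Omega$, and $N_t=\partial(\Omega\cup\{u<t\})$ for $t>0$. Then $N_t$ is a connected $C^{1,\alpha}$ surface of area at most $e^t\operatorname{Area}(N_0)$. For almost every $t$, its weak mean curvature $H$ equals $|\nabla u|$ almost everywhere. For all $0\leq s<t$,
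\begin{equation}\label{growth}
\int_{N_t}H^2-\int_{N_s}H^2\leq\int_s^t\left(8\pi-\int_{N_\tau}\left(S+\frac12H^2\right)\right)d\tau .
\end{equation}
Here the constant $8\pi$ again comes from the Gauss-Bonnet theorem on a connected level set.

We can now prove Theorem \ref{D}.

\begin{theorem}
Let $(M,g)$ be a complete three-dimensional manifold without conjugate points, with $S\geq-6K$ for a constant $K\geq0$. Then at every point $p$,
\begin{equation*}
\frac1{4\pi}\int_{\Sigma_p}H_\infty(v)\,dv\leq 2\sqrt K .
\end{equation*}
Equality holds at some point if and only if $M$ has constant curvature $-K$.
\end{theorem}

\begin{proof}
We may assume that $M$ is simply connected, so that $p$ is a pole. Let $u$ be the proper solution starting from $\Omega=B_\rho$, with $\rho$ small. Below, $C$ does not depend on $\rho$. Write $A_0=\operatorname{Area}(\partial B_\rho)$ and $F(t)=\int_{N_t}H^2$. Then
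\begin{equation*}
A_0=4\pi\rho^2+O(\rho^4),\qquad F(0)\leq16\pi+C\rho^2 .
\end{equation*}
By \eqref{growth}, for $0\leq s<t$,
\begin{equation*}
F(t)-F(s)\leq\int_s^t\left(8\pi+6KA_0e^\tau-\frac12F(\tau)\right)d\tau .
\end{equation*}
Hence $e^{t/2}\left(F(t)-16\pi-4KA_0e^t\right)$ is nonincreasing, and
\begin{equation*}
F(t)\leq(1+C\rho^2)\left(16\pi+4KA_0e^t\right).
\end{equation*}
Define $\sigma=\sigma(t)$ by $4\pi s_K(\sigma)^2=A_0e^t$, with $s_K$ as in the proof of Lemma \ref{test}. Then $\sigma(0)=\rho+O(\rho^3)$ and $dt=2(s_K'/s_K)\,d\sigma$. For almost every $t$, the Cauchy-Schwarz inequality gives
\begin{equation*}
\int_{N_t}|\nabla u|\leq\sqrt{A_0e^tF(t)}\leq\Lambda(t):=8\pi(1+C\rho^2)\,s_K(\sigma)\,s_K'(\sigma).
\end{equation*}
Moreover,
\begin{equation*}
\int_0^\infty\frac{dt}{\Lambda(t)}=\frac1{4\pi(1+C\rho^2)}\int_{\sigma(0)}^\infty\frac{d\sigma}{s_K(\sigma)^2}
=\frac1{4\pi}\left(\frac1\rho-\sqrt K\right)+O(\rho).
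\end{equation*}

Choose $T$ such that $c_\rho=\int_0^T\Lambda^{-1}dt$ is within $\rho$ of this integral, and set
\begin{equation*}
f=\int_{\min(u,T)}^T\frac{dt}{\Lambda(t)} .
\end{equation*}
Since $u$ is proper, $f$ is Lipschitz with compact support. It equals $c_\rho$ on $\partial B_\rho$, and by the co-area formula,
\begin{equation*}
\int_{M\setminus B_\rho}|\nabla f|^2=\int_0^T\frac1{\Lambda(t)^2}\int_{N_t}|\nabla u|\,dt\leq c_\rho .
\end{equation*}
Therefore
\begin{equation*}
Q_\rho(f)\geq c_\rho-\frac1{4\pi\rho}\geq-\frac{\sqrt K}{4\pi}-C\rho .
\end{equation*}
Lemma \ref{test} applies, and together with Lemma \ref{Jacobi} it gives
\begin{equation*}
\frac1{4\pi}\int_{\Sigma_p}H_\infty(v)\,dv\leq-2\bar\mu\leq2\sqrt K .
\end{equation*}
If equality holds, then $\bar\mu=-\sqrt K$, and $M$ has constant curvature $-K$ by Lemma \ref{test}. Conversely, $H_\infty=2\sqrt K$ when the curvature is $-K$.
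\end{proof}

\end{document}
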